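# The X-ray transform of symmetric tensors on compact Lie groups and symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ilmavirta proved that a function on a nontrivial compact connected Lie group is determined by its integrals over closed geodesics, unless the group is $S^1$ or $S^3$. We solve the corresponding problem for symmetric tensors of every order on every compact symmetric space. In order $m\ge1$, the kernel of the X-ray transform is larger than the space of potential tensors exactly when the space has a simply connected direct factor with restricted root system $C_n$ and $m\ge 2n-1$. For Lie groups these factors are the groups $Sp(n)$. The case $m=2$ classifies the infinitesimally rigid compact symmetric spaces.

## 1. Introduction

Let $M$ be a compact connected Riemannian symmetric space of positive dimension. An *$m$-tensor* is a complex symmetric covariant tensor field of order $m$. We view it as a function on $TM$ that is a homogeneous polynomial on each fibre. The geodesic vector field $X$ maps $(m-1)$-tensors to $m$-tensors; it is the symmetrized covariant derivative.

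A tensor $f$ has *zero energy* if $\int f(\dot\gamma)\,dt=0$ for every closed geodesic $\gamma$. It is *potential* if $f=Xh$ for a tensor $h$; for $m=0$ this means $f=0$. Potential tensors have zero energy. Tensor tomography asks for the converse:

> $(T_m)$ Every smooth zero-energy $m$-tensor on $M$ is potential.

Property $(T_2)$ is called *infinitesimal rigidity* [GG].

### Previous results

* **Functions.** Ilmavirta [I1] proved that $(T_0)$ holds on a compact connected Lie group with a bi-invariant metric, also for distributions, unless the group is $S^1$ or $S^3$. He credits Grinberg with the semisimple case for continuous functions. Klein, Thorbergsson and Verhóczki [KTV] proved $(T_0)$ for simply connected irreducible spaces other than spheres, using only the shortest closed geodesics.
* **Orders one and two.** Michel [Mi] and Tsukamoto [T] proved the infinitesimal rigidity of the projective spaces that are not spheres. Gasqui and Goldschmidt treated complex quadrics, Grassmannians and certain products, family by family; see [GG].
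* **All orders.** Property $(T_m)$ is known for all $m$ on flat tori of dimension at least two (see [I2]), on $\mathbb{RP}^k$ (Bailey and Eastwood [BE]) and on $\mathbb{CP}^k$ (Eastwood and Goldschmidt [EG]), for $k\ge2$.

I know of no earlier classification for any $m\geq1$, and of no earlier result in all orders for an irreducible space of rank at least two.

### New results

A *$C_n$-space* is a simply connected irreducible compact symmetric space with restricted root system $C_n$, where $C_1=A_1$ and $C_2=B_2$. By Cartan's classification [H1], these are:

| $n$ | $C_n$-spaces |
|---|---|
| $1$ | the spheres $S^k$, $k\ge2$ |
| any $n\ge2$ | $Sp(n)$, $Sp(n)/U(n)$, $SU(2n)/S(U(n)\times U(n))$, $SO(4n)/U(2n)$, $Sp(2n)/(Sp(n)\times Sp(n))$ |
| $2$ | also the quadrics $SO(k+2)/(SO(2)\times SO(k))$, $k\ge3$ |
| $3$ | also $E_7/(E_6\cdot U(1))$ |

A *factor* of $M$ is a space $M_1$ such that $M$ is globally isometric to $M_1\times M'$. Here $M'$ may be a point.

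**Theorem.** *Let $M$ be a compact connected symmetric space of positive dimension.*

1. *For $m\ge1$, property $(T_m)$ fails if and only if $M$ has a factor that is a $C_n$-space with $2n-1\le m$.*
2. *Property $(T_0)$ fails if and only if $M$ is a sphere $S^k$, $k\ge1$.*

*The same statements hold for distributional tensors.*

Part 1 is the new result. Part 2 follows from known arguments and is included for completeness.

**Corollary A.** *On a nontrivial compact connected Lie group with a bi-invariant metric, and for $m\ge1$, property $(T_m)$ fails if and only if the group has a direct factor $Sp(n)$ with $2n-1\le m$.*

Thus tensor tomography holds in all orders on $SU(k)$ and $SO(k)$ for $k\ge3$, on $U(k)$ for $k\geq 2$, and on the exceptional groups. On $Sp(n)$ with $n\ge2$ it holds exactly for $m\le2n-2$.

**Corollary B.** *A compact symmetric space is infinitesimally rigid if and only if it has no factor $S^k$ with $k\ge2$. The same condition is equivalent to the exactness of all zero-energy one-forms.*

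### Method

As in [I1] and [GG], we start by restricting to flat tori. This gives a solution of $Xu=f$ that is rational in the velocity, and the problem is to remove its poles. We first split off the Killing tensors, which are the ambiguity in $u$ (§3). Poles can then occur only along the long-root walls of $C_n$-factors (§4), and such a pole forces $m\ge2n-1$ (§5). Explicit examples show that this bound is sharp (§6).

The algebraic problem is analogous to Dixmier's theorem on adjoint vector fields [D] and its extension by Panyushev [P]. The fibre product in §3 is modelled on Knop's polarized cotangent bundle [Kn]. Killing tensors on symmetric spaces are studied in [MN] and, through the normalization of the moment image, in [Ki]. We do not use results from these five papers.

## 2. Preliminaries

### 2.1. Roots and the unit lattice

We use the standard structure theory in [H1]. Write $M=G/K$, where $G$ is the identity component of the isometry group and $K$ is the stabilizer of a point $o$. Let $\theta$ be the involution and $\mathfrak g=\mathfrak k\oplus\mathfrak p$ its eigenspace decomposition. Fix an inner product on $\mathfrak g$ invariant under $G$ and $\theta$. We write the adjoint action as $gx$.

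Let $\mathfrak a\subset\mathfrak p$ be maximal abelian. A *weight* $\mu\in\mathfrak a^*$ means that $H\in\mathfrak a$ acts by $i\mu(H)$. Let $\Sigma$ be the set of restricted roots, with coroots $\alpha^\vee$ and Weyl group $W$. The root spaces are $\mathfrak g_\alpha\subset\mathfrak g_{\mathbb C}$, and $\mathfrak p_\alpha=\mathfrak p\cap(\mathfrak g_\alpha+\mathfrak g_{-\alpha})$. An element of $\mathfrak a_{\mathbb C}$ is *regular* if no root vanishes on it.

Let $K_{\mathfrak a}$ and $L$ be the centralizers of $\mathfrak a$ in $K$ and in $G$. Then $L$ is connected, $L=K_{\mathfrak a}\exp\mathfrak a$, and $K=K^0K_{\mathfrak a}$. Put
$$\Lambda=\{H\in\mathfrak a:\exp H\in K\}.$$
The closed geodesics are the curves $g\exp(sH)o$, $0\le s\le1$, with $g\in G$ and $0\neq H\in\Lambda$.

For every root, $\pi\alpha^\vee\in\Lambda$ and $\alpha(\Lambda)\subset\pi\mathbb Z$. A space of compact type is simply connected if and only if the vectors $\pi\alpha^\vee$ generate $\Lambda$.

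Call an indivisible root $\alpha$ *good* if $\alpha(\Lambda)=\pi\mathbb Z$. Otherwise $\alpha(\Lambda)=2\pi\mathbb Z$, and we call $\alpha$ *bad*.

**Lemma 1.** *The bad roots are exactly the long roots of those factors of $M$ that are $C_n$-spaces.*

*Proof.* A $C_n$-space has roots $\pm2x_j$ and $\pm x_j\pm x_l$, and lattice $\pi\mathbb Z^n$. So the long roots $\pm 2x_j$ of such a factor are bad.

Conversely, let $\alpha$ be bad. Then $\alpha(\beta^\vee)$ is even for all $\beta\in\Sigma$. Inspection of the irreducible root systems, including $BC_n$, shows that $\alpha$ is a long root in a component of type $C_n$. Let $\mathfrak g=\mathfrak g_1\oplus\mathfrak g'$ and $\mathfrak a=\mathfrak a_1\oplus\mathfrak a'$ be the corresponding splittings.

By $W$-invariance all the roots $2x_j$ are bad. Hence the projection of $\Lambda$ to $\mathfrak a_1$ lies in $\pi\mathbb Z^n\subset\Lambda$, and
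$$\Lambda=\pi\mathbb Z^n\oplus(\Lambda\cap\mathfrak a').$$

Let $G_1,G'$ be the connected subgroups with Lie algebras $\mathfrak g_1,\mathfrak g'$. The map $G_1o\times G'o\to M$, $(g_1o,g'o)\mapsto g_1g'o$, is a Riemannian covering. Every point of its domain is conjugate under the isotropy group to a point $(\exp(A_1)o,\exp(A')o)$ with $A_1\in\mathfrak a_1$ and $A'\in\mathfrak a'$. If this point lies over $o$, then $A_1+A'\in\Lambda$, so $A_1,A'\in\Lambda$. The covering therefore has one sheet. The factor $G_1o$ has lattice $\pi\mathbb Z^n$, so it is simply connected. ∎

### 2.2. Reduction to polynomial maps

A distributional tensor $f$ has *zero energy* if the smooth tensor $\int_G\chi(g)\,g^*f\,dg$ has zero energy for every $\chi\in C^\infty(G)$. This is the usual definition by duality: for each closed geodesic $\gamma$, the distribution $g\mapsto\int_{g\gamma}f$ on $G$ vanishes.

**Lemma 2.** *Property $(T_m)$, its version for $G$-finite tensors, and its version for distributions are equivalent.*

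*Proof.* The symbol of $X$ is multiplication by a linear form, so $X^*X$ is elliptic. Every distributional tensor thus has a decomposition $f=f^s+Xh$ with $X^*f^s=0$, where $h$ is smooth if $f$ is. The tensor $f$ is potential if and only if $f^s=0$. So it suffices to deduce the distributional version from the $G$-finite one.

If $f$ has zero energy, so does $f^s$. Each $G$-isotypic component of $f^s$ is smooth and $G$-finite, has zero energy, and is killed by $X^*$. If it is potential, it is orthogonal to itself and vanishes. Hence $f^s=0$. ∎

For a finite-dimensional unitary $G$-module $V$, let $F$ be the space of $K$-equivariant polynomial maps $\mathfrak p\to V$. We extend these to $K_{\mathbb C}$-equivariant maps on $\mathfrak p_{\mathbb C}$. Then $F$ is a graded module over $R=\mathbb C[\mathfrak p_{\mathbb C}]^K$.

A homogeneous $f\in F$ and a functional $\ell\in V^*$ define a tensor by $f^\ell(g_*v)=\ell(gf(v))$ for $g\in G$, $v\in\mathfrak p$. Differentiating along $g\exp(sv)o$ gives $X(f^\ell)=(Xf)^\ell$, where we define
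$$(Xf)(v)=v\cdot f(v).$$
This operator on $F$ is $R$-linear.

Let $E$ be a finite-dimensional $G$-invariant space of zero-energy $m$-tensors. Take $V=E^*$, and let $f(v)$ be evaluation at $v\in\mathfrak p=T_oM$. Then $f\in F$ has degree $m$, and $E=\{f^\ell:\ell\in V^*\}$. To prove $(T_m)$ it suffices to show that $f\in XF$.

Decompose $V^{K_{\mathfrak a}}=\bigoplus_\mu V_\mu$ into weight spaces. Then $V_0=V^L$, and we put
$$d=\dim V^L.$$
Since $\exp\Lambda\subset K_{\mathfrak a}$, each of these weights satisfies $\mu(\Lambda)\subset2\pi\mathbb Z$. Thus $\Lambda\cap\ker\mu$ is a full lattice in $\ker\mu$.

For $H\in\mathfrak a$ write $f(H)=\sum f_\mu(H)$ with $f_\mu(H)\in V_\mu$. Zero energy gives $\int_0^1\exp(sH)f(H)\,ds=0$ for $0\ne H\in\Lambda$. Hence $f_\mu$ vanishes at the nonzero points of $\Lambda\cap\ker\mu$. If $m\ge1$ or $\dim\mathfrak a\ge2$, it follows that
$$f_0=0,\qquad \mu\text{ divides }f_\mu\ \text{ for every }\mu\ne0. \tag{1}$$

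For $m=0$ and rank at least two, (1) gives $f=0$. The spaces of rank one are spheres and projective spaces. On spheres, odd functions violate $(T_0)$. In the other rank-one spaces every point lies on a totally geodesic $\mathbb{RP}^2$, so Funk's theorem (see [KTV, Theorem 1.3]) gives $(T_0)$. This proves part 2 of the Theorem. From now on $m\ge1$.

### 2.3. Invariant theory

Restriction identifies $R$ with the polynomial ring $\mathbb C[\mathfrak a_{\mathbb C}]^W$, and $S=\mathbb C[\mathfrak a_{\mathbb C}]$ is a free $R$-module of finite rank. For $H\in\mathfrak a_{\mathbb C}$, let $\mathfrak m_H\subset R$ be the corresponding maximal ideal and $Y_H\subset\mathfrak p_{\mathbb C}$ its zero set. We use these results of Kostant and Rallis [KR].

* **(K1)** The ring $\mathbb C[\mathfrak p_{\mathbb C}]$ is free over $R$, and each ideal $\mathfrak m_H\mathbb C[\mathfrak p_{\mathbb C}]$ is radical. (General $H$ follows from $H=0$ by taking leading forms.)
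* **(K2)** The Jordan components of an element of $\mathfrak p_{\mathbb C}$ lie in $\mathfrak p_{\mathbb C}$. The fibre $Y_H$ consists of the elements whose semisimple part is $K_{\mathbb C}$-conjugate to $H$. It has pure dimension $\dim\mathfrak p-\dim\mathfrak a$ and contains finitely many $K_{\mathbb C}$-orbits. For regular $H$, it is the single orbit $K_{\mathbb C}/(K_{\mathfrak a})_{\mathbb C}$.
* **(K3)** For $x\in\mathfrak p_{\mathbb C}$, we have $\dim G_{\mathbb C}x=2\dim K_{\mathbb C}x$. The centralizer of $x$ in $\mathfrak p_{\mathbb C}$ has dimension $\dim\mathfrak p-\dim K_{\mathbb C}x$.

A flat factor only adds invariant linear coordinates, and $K=K^0K_{\mathfrak a}$. So these facts apply to our pair $(G,K)$.

By (K1) and averaging over $K$, the finitely generated graded $R$-module $F$ is free, and
$$\mathfrak m_HF=\{b\in F:\ b|_{Y_H}=0\}. \tag{2}$$
Equivariant maps on a closed orbit extend to $\mathfrak p_{\mathbb C}$. Hence evaluation at a regular $H$ is an isomorphism
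$$F/\mathfrak m_HF\cong V^{K_{\mathfrak a}}. \tag{3}$$

We also need the following standard fact; compare [BK]. We write $\operatorname{Mor}_P$ for $P$-equivariant polynomial maps.

**Lemma 3.** *Let $\Gamma$ be a connected complex reductive group and $V$ a finite-dimensional rational $\Gamma$-module. Let $P$ be a parabolic subgroup with Levi subgroup $L_{\mathbb C}$ and nilradical $\mathfrak n$. Let $\mathfrak c$ be a central subspace of $\mathfrak l_{\mathbb C}$ containing an element $H$ whose centralizer is $\mathfrak l_{\mathbb C}$. Then the restriction*
$$\operatorname{Mor}_P(\mathfrak c\oplus\mathfrak n,V)\to\operatorname{Mor}_P(\mathfrak n,V)$$
*is surjective, and $\dim\operatorname{Mor}_P(\mathfrak n,V)=\dim V^{L_{\mathbb C}}$.*

*Proof.* The variety $T^*(\Gamma/P)=\Gamma\times_P\mathfrak n$ has trivial canonical bundle, and it is projective and generically finite over an affine variety. Grauert–Riemenschneider vanishing therefore gives $H^1(\Gamma/P,S^j\mathfrak n^*)=0$ for all $j$; see [Br].

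Suppose $A\to A'$ is a surjection of finite-dimensional $P$-modules whose kernel has a filtration with quotients of the form $S^j\mathfrak n^*$. By this vanishing, Frobenius reciprocity and reductivity of $\Gamma$, the map $(A\otimes V)^P\to(A'\otimes V)^P$ is surjective.

The group $P$ acts trivially on $(\mathfrak c\oplus\mathfrak n)/\mathfrak n$. So this applies to $S^j(\mathfrak c\oplus\mathfrak n)^*\to S^j\mathfrak n^*$, which proves the first claim. It also applies to the leading-term maps $\mathbb C[H+\mathfrak n]_{\le j}\to S^j\mathfrak n^*$. Therefore
$$\dim\operatorname{Mor}_P(\mathfrak n,V)=\dim\operatorname{Mor}_P(H+\mathfrak n,V).$$
Since $H+\mathfrak n=PH\cong P/L_{\mathbb C}$, the right side is $\dim V^{L_{\mathbb C}}$. ∎

## 3. Splitting off the Killing tensors

**Proposition 4.** *The $R$-module $F$ has a basis $\kappa_1,\dots,\kappa_d,h_1,\dots,h_r$ with $X\kappa_j=0$ for all $j$.*

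*Proof.* Consider
$$Z=\operatorname{Spec}\big(\mathbb C[\mathfrak p_{\mathbb C}]\otimes_RS\big)=\{(x,H):x\in Y_H\}.$$
Its coordinate ring is finite and free over $\mathbb C[\mathfrak p_{\mathbb C}]$, so $Z$ is Cohen–Macaulay. By (K1) and (K2), the projection $Z\to\mathfrak a_{\mathbb C}$ is flat with reduced fibres, and the fibres over regular points are smooth. Thus the singular locus of $Z$ lies over the root hyperplanes and is nowhere dense in each fibre. It has codimension at least two, so $Z$ is normal by Serre's criterion.

The part $Z^\circ$ over the regular set is dense by flatness. The map $(k,H)\mapsto(kH,H)$ identifies it with $K_{\mathbb C}/(K_{\mathfrak a})_{\mathbb C}\times\mathfrak a_{\mathbb C}^{\rm reg}$.

Choose positive roots. Let $P\subset G_{\mathbb C}$ be the parabolic subgroup with Levi subgroup $L_{\mathbb C}$ and nilradical $\mathfrak n=\bigoplus_{\alpha>0}\mathfrak g_\alpha$. Note that $\dim\mathfrak n=\dim\mathfrak p-\dim\mathfrak a$.

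Let $\varphi\in\operatorname{Mor}_P(\mathfrak a_{\mathbb C}\oplus\mathfrak n,V)$. Then $\varphi(H)\in V^L$ for $H\in\mathfrak a_{\mathbb C}$. So
$$\psi(kH,H)=k\varphi(H)$$
defines an equivariant regular map on $Z^\circ$, and $x\cdot\psi(x,H)=0$.

Since $G_{\mathbb C}=GP$, we can write $k=gp$ with $g$ in the compact group $G$ and $p\in P$. With $x=kH$ and $y=pH$, this gives
$$x=gy,\qquad y\in H+\mathfrak n,\qquad \psi(x,H)=g\varphi(y). \tag{4}$$
Here $|y|=|x|$, so $\psi$ is bounded on bounded sets. By normality it extends to a regular map on $Z$, that is, to an element of $F\otimes_RS$. By compactness of $G$, a representation (4) exists at every point of $Z$.

Choose a homogeneous $R$-basis $s_0=1,s_1,\dots$ of $S$, with $\deg s_j>0$ for $j>0$. Expand $\psi=\sum\psi_j\otimes s_j$ and put $\kappa_\varphi=\psi_0$. Then $X\kappa_\varphi=0$, and $\kappa_\varphi(x)=\psi(x,0)$ for $x\in Y_0$. The map $\varphi\mapsto\kappa_\varphi$ is linear and preserves degrees.

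We claim that $\kappa_\varphi\in\mathfrak m_0F$ implies $\varphi|_{\mathfrak n}=0$. By (K2), there is $x\in Y_0$ with $\dim K_{\mathbb C}x=\dim\mathfrak n$. Formula (4) at $(x,0)$ gives $y\in\mathfrak n$ that is conjugate to $x$ and satisfies $\varphi(y)=0$. By (K3), the stabilizer of $y$ in $G_{\mathbb C}$ has dimension $\dim\mathfrak g-2\dim\mathfrak n=\dim\mathfrak l$. Hence $\dim Py\ge\dim\mathfrak n$, so $Py$ is dense in $\mathfrak n$. Equivariance of $\varphi$ proves the claim.

By Lemma 3 there are homogeneous $\varphi_1,\dots,\varphi_d$ whose restrictions to $\mathfrak n$ are linearly independent. The elements $\kappa_{\varphi_j}$ are then independent modulo $\mathfrak m_0F$. By the graded Nakayama lemma they extend to a basis of $F$. ∎

## 4. Good walls carry no poles

Fix an indivisible root $\alpha$. Put $\mathfrak b=\ker\alpha\subset\mathfrak a$, and let $G^\alpha$ be the centralizer of $\mathfrak b$ in $G$. This group is compact, connected and $\theta$-stable, and
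$$\mathfrak g^\alpha\cap\mathfrak p=\mathfrak b\oplus\mathfrak q,\qquad \mathfrak q=\mathbb R\alpha^\vee\oplus\mathfrak p_\alpha\oplus\mathfrak p_{2\alpha}.$$
Call $H\in\mathfrak b_{\mathbb C}$ *general* if the only roots and weights of $V$ that vanish on $H$ are real multiples of $\alpha$. Such elements form a dense Zariski open subset of $\mathfrak b_{\mathbb C}$.

Any nonzero vector of $\mathfrak p_\alpha$ generates, together with $\alpha^\vee$, a $\theta$-stable subalgebra $\mathfrak s\cong\mathfrak{su}(2)$. The plane $(\mathfrak s\cap\mathfrak p)_{\mathbb C}$ contains two nilpotent lines, $\mathbb Ce$ and $\mathbb C\bar e$.

Inside $\mathfrak s_{\mathbb C}$, the element $e$ is conjugate to a vector $e'\in\mathfrak g_\alpha$, which belongs to an $\mathfrak{sl}_2$-triple with semisimple element $-i\alpha^\vee$. This semisimple element acts on $\mathfrak g_{j\alpha}$ by $2j$. So its eigenvalues on $\mathfrak g^\alpha_{\mathbb C}$ are even, and its zero eigenspace is $\mathfrak l_{\mathbb C}$. With $\mathfrak n^\alpha=\mathfrak g_\alpha\oplus\mathfrak g_{2\alpha}$, the representation theory of $\mathfrak{sl}_2$ gives
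$$\dim(\mathfrak g^\alpha_{\mathbb C})_e=\dim\mathfrak l,\qquad [\mathfrak l_{\mathbb C}+\mathfrak n^\alpha,e']=\mathfrak n^\alpha. \tag{5}$$
Here and below, an element used as a subscript denotes its centralizer.

**Lemma 5.** *Let $H\in\mathfrak b_{\mathbb C}$ be general and $x=H+e$. Then $(\mathfrak p_{\mathbb C})_x=\mathfrak b_{\mathbb C}\oplus\mathbb Ce$. The set $K_{\mathbb C}(H+e)\cup K_{\mathbb C}(H+\bar e)$ is dense in $Y_H$. If $\alpha$ is good, $K_{\mathbb C}x$ alone is dense.*

*Proof.* By the Jordan decomposition, $(\mathfrak g_{\mathbb C})_x=(\mathfrak g^\alpha_{\mathbb C})_e$. Then (5) and (K3) give $\dim(\mathfrak p_{\mathbb C})_x=\dim\mathfrak a$, which proves the first assertion. By (K3) for $G^\alpha$, the orbit of $e$ under $(K\cap G^\alpha)_{\mathbb C}$ has dimension $\dim\mathfrak q-1$.

By (K2), $Y_H=K_{\mathbb C}(H+\mathcal N)$, where $\mathcal N$ is the set of nilpotent elements of $\mathfrak q_{\mathbb C}$. This set lies in the null cone of the invariant quadratic form on $\mathfrak q_{\mathbb C}$. If $\dim\mathfrak q\ge3$, the cone is irreducible, so the orbit of $e$ is dense in it.

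If $\dim\mathfrak q=2$, the cone is $\mathbb Ce\cup\mathbb C\bar e$, and $\exp((\mathfrak s\cap\mathfrak k)_{\mathbb C})$ is transitive on each punctured line. If moreover $\alpha$ is good, choose $\lambda\in\Lambda$ with $\alpha(\lambda)=\pi$. Then $\exp\lambda\in K$ fixes $\mathfrak a$ and acts by $-1$ on $\mathfrak p_\alpha$, so it interchanges the two lines. ∎

**Lemma 6.** *If $\alpha$ is good and $H\in\mathfrak b_{\mathbb C}$ is general, the kernel of $X$ on $F/\mathfrak m_HF$ has dimension at most $d$.*

*Proof.* Put $x=H+e$ and $\Gamma=G^\alpha_{\mathbb C}$. Let $b\in F$ satisfy $Xb\in\mathfrak m_HF$. By (2) and Lemma 5, the vector $b(x)$ determines $b$ modulo $\mathfrak m_HF$. It therefore suffices to show that $b(x)\in V^{\Gamma_e}$ and that $\dim V^{\Gamma_e}\le d$.

*The identity component of $\Gamma_e$ fixes $b(x)$.* We have $x\cdot b(x)=0$, so both Jordan components $H$ and $e$ kill $b(x)$. Since $H$ is general, all of $\mathfrak b$ kills $b(x)$. By equivariance, $(K_{\mathbb C})_x$ fixes $b(x)$. The assertion follows from Lemma 5, because
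$$\operatorname{Lie}\Gamma_e=(\mathfrak g_{\mathbb C})_x=(\mathfrak k_{\mathbb C})_x\oplus(\mathfrak p_{\mathbb C})_x.$$

*All of $\Gamma_e$ fixes $b(x)$.* The centralizer of $\mathfrak s_{\mathbb C}$ in $\Gamma$ is a Levi factor of $\Gamma_e$ [CM, §3.7]. Its maximal compact subgroup $C=Z_{G^\alpha}(\mathfrak s)$ thus meets every component of $\Gamma_e$. The group $C$ is $\theta$-stable and centralizes $\mathfrak a=\mathfrak b\oplus\mathbb R\alpha^\vee$.

Write $c\in C$ as $c=k\exp A$ with $k\in K_{\mathfrak a}$ and $A\in\mathfrak a$. Then $\exp 2A=\theta(c)^{-1}c$ centralizes $\mathfrak s$, so $\alpha(A)\in\pi\mathbb Z$. Because $\alpha$ is good, $A=\lambda+A'$ with $\lambda\in\Lambda$ and $A'\in\mathfrak b$. The element $\exp A'$ lies in $C$ and fixes $b(x)$. The element $k\exp\lambda$ lies in $K\cap C$, so it fixes $x$ and hence $b(x)$. Thus $c$ fixes $b(x)$.

*The dimension bound.* We may replace $e$ by its conjugate $e'$. Let $P^\alpha=L_{\mathbb C}\exp\mathfrak n^\alpha$, a parabolic subgroup of $\Gamma$. By (5), the orbit $P^\alpha e'$ is open and dense in $\mathfrak n^\alpha$.

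A vector in $V^{\Gamma_{e'}}$ defines an equivariant regular map from the nilpotent orbit $\mathcal O=\Gamma e'$ to $V$. There are finitely many nilpotent orbits and they have even dimension, so $\overline{\mathcal O}\setminus\mathcal O$ has codimension at least two. The map therefore extends to the normalization of $\overline{\mathcal O}$, and its components are integral over $\mathbb C[\overline{\mathcal O}]$.

The restrictions of these components to $P^\alpha e'$ are rational functions on $\mathfrak n^\alpha$ that are integral over $\mathbb C[\mathfrak n^\alpha]$. Hence they are polynomials. This embeds $V^{\Gamma_{e'}}$ in $\operatorname{Mor}_{P^\alpha}(\mathfrak n^\alpha,V)$, which has dimension $d$ by Lemma 3. ∎

For a factor of $M$ that is a $C_n$-space, with long roots $\pm2x_j$, put
$$\Delta=x_1^2\cdots x_n^2\in R.$$
It generates the prime ideal of invariants that vanish on the wall $x_1=0$.

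**Proposition 7.** *If $f\in F$ satisfies (1), then $f=X(b/q)$ for some $b\in F$, where $q$ is a product of powers of the polynomials $\Delta$ of the $C_n$-factors of $M$. In particular, $f\in XF$ if there are no bad roots.*

*Proof.* Take the basis of Proposition 4. Since $H\cdot\kappa_j(H)=0$, we have $\kappa_j(H)\in V_0$ for generic $H$, and hence for all $H\in\mathfrak a_{\mathbb C}$. Let $h_j'(H)$ be the projection of $h_j(H)$ to $V'=\bigoplus_{\mu\ne0}V_\mu$. By (3), for every regular $H$ the $\kappa_j(H)$ form a basis of $V_0$ and the $h_j'(H)$ form a basis of $V'$.

By (1), the map $\sum_{\mu\ne0}f_\mu/(i\mu)$ is polynomial. Write it as $\sum c_jh_j'$. The $c_j$ are rational functions on $\mathfrak a_{\mathbb C}$ with no poles at regular points, and
$$f=\sum c_j\,Xh_j$$
on $\mathfrak a_{\mathbb C}$. The vectors $(Xh_j)(H)$ are independent for generic $H$, so equivariance makes the $c_j$ invariant under $W$. Thus $c_j\in\operatorname{Frac}R$. The identity holds on $\mathfrak p_{\mathbb C}$ because $K_{\mathbb C}\mathfrak a_{\mathbb C}$ is dense.

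Let $q\in R$ be the least common denominator of the $c_j$, and put $b=\sum(qc_j)h_j$. Let $p$ be a prime factor of $q$. Some $qc_j$ is not divisible by $p$. Since $c_j$ has no poles at regular points, the hypersurface $p=0$ must be the image of a wall $\ker\alpha$, with $\alpha$ indivisible.

Choose a general $H$ in the complexified wall with $(qc_j)(H)\ne0$. Then $\kappa_1,\dots,\kappa_d,b$ are independent in $F/\mathfrak m_HF$. They all lie in the kernel of $X$ there, since $Xb=qf$. By Lemma 6, $\alpha$ is bad. By Lemma 1, $p$ is a scalar multiple of one of the polynomials $\Delta$. ∎

## 5. A pole on a bad wall forces $m\ge2n-1$

**Proposition 8.** *Let $u=b/q$ be homogeneous of degree $m-1$, with $b\in F$ and $q$ as in Proposition 7. Suppose that $Xu\in F$ and that $u|_{\mathfrak a}$ is polynomial. If $u$ has a pole of order $N\ge1$ along the hypersurface $\Delta=0$ of a $C_n$-factor, then*
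$$m-1\ge2N(n-1).$$

*Proof.* Write $\mathfrak p=\mathfrak p_1\oplus\mathfrak p'$ and $\mathfrak a=\mathfrak a_1\oplus\mathfrak a'$, where the first summands belong to this factor. We may assume that $q=\Delta^N\delta$, where $\delta$ depends only on $\mathfrak p'$, and that $b\notin\Delta F$.

Every $v\in\mathfrak p_1$ is conjugate into $\mathfrak a_1$ by an element of $K$ fixing $\mathfrak p'$. Since $u|_{\mathfrak a}$ is a polynomial of degree $m-1$, for each $H'\in\mathfrak a'$ we get
$$|b(v+H')|\le C_{H'}\,|\Delta(v)|^N(1+|v|)^{m-1},\qquad v\in\mathfrak p_1. \tag{6}$$

*Step 1: coordinates.* By [KR, Proposition 23], the noncompact dual of $\mathfrak g_1$ has a $\theta$-stable split subalgebra with Cartan subalgebra $i\mathfrak a_1$ and root system $C_n$. Dually, $(\mathfrak g_1,\mathfrak k_1)$ contains the symmetric pair $(\mathfrak{sp}(n),\mathfrak u(n))$, with the same $\mathfrak a_1$. The complexified tangent space of this pair consists of the matrices
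$$v(z,w)=\begin{pmatrix}0&z\\-w&0\end{pmatrix},$$
where $z$ and $w$ are complex symmetric $n\times n$ matrices. The real points are given by $w=\bar z$, and $\mathfrak a_1$ by $z=w=\operatorname{diag}(x_1,\dots,x_n)$. By $U(n)$-invariance, $\Delta(v(z,w))=\det z\det w$.

Put $B(z,w,H')=b(v(z,w)+H')$. By (6),
$$\deg_{(z,w)}B\le2nN+m-1. \tag{7}$$
Also by (6), all $(z,w)$-derivatives of $B$ of order less than $2N$ vanish at the points $(z,\bar z,H')$ with $\det z=0$ and $H'$ real. The variety $D=\{\det z=0\}$ is irreducible, so $\{(z,\bar z):z\in D\}$ is Zariski dense in $D\times D$. These derivatives therefore vanish on all of $D\times D\times\mathfrak a'_{\mathbb C}$.

*Step 2: the leading polar coefficient.* Restrict to diagonal matrices $z=\operatorname{diag}(z_j)$ and $w=\operatorname{diag}(w_j)$. Then
$$v(z,w)=\sum v_j,\qquad v_j=z_jE_j^+-w_jE_j^-,$$
where $E_j^\pm$ are the standard nilpotent generators of $n$ commuting copies of $\mathfrak{sl}_2$.

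Since $b\notin\Delta F$, we have $b\notin\mathfrak m_HF$ for some general $H$ in the wall $x_1=0$. Apply (2) and Lemma 5, taking for $\mathfrak s_{\mathbb C}$ the first copy of $\mathfrak{sl}_2$. They show that $B$ is not identically zero on at least one of the two sets of diagonal pairs $\{w_1=0\}$ and $\{z_1=0\}$.

The two cases are symmetric, so assume that the restriction $B_0$ of $B$ to the diagonal pairs with $w_1=0$ is nonzero. On this set $\det w=0$. By Step 1,
$$z_j^{2N}\ \text{ divides }B_0\quad\text{for } j=1,\dots,n. \tag{8}$$

*Step 3: $w_j^{2N}$ also divides $B_0$ for $j\ge2$.* The map $Xb=\Delta^N\delta\,Xu$ vanishes when $w_1=0$. Hence
$$(v_1+v_2+\dots+v_n+H')\cdot B_0=0.$$
The summands commute, and $v_1$ is nilpotent. For generic values of the variables the other summands are semisimple, and the eigenvalues of $v_j$ are integer multiples of $i\sqrt{z_jw_j}$. The variables $z_jw_j$ (for $j\geq2$) and $H'$ are independent. So, generically, a sum of joint eigenvalues vanishes only if each term does. It follows that $v_j\cdot B_0=0$ identically for each $j\ge2$.

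Fix $j\ge2$, and decompose $V$ into irreducible modules for the $j$-th copy of $\mathfrak{sl}_2$. Realize these as spaces of binary forms in $\xi,\eta$, with $E_j^+=\xi\partial_\eta$ and $E_j^-=\eta\partial_\xi$. For $z_jw_j\neq0$, the kernel of $v_j$ is zero on forms of odd degree. On forms of degree $2l$ it is spanned by $(z_j\xi^2+w_j\eta^2)^l$. So each nonzero component of $B_0$ has the form
$$c\,(z_j\xi^2+w_j\eta^2)^l.$$

Both $cz_j^l$ and $cw_j^l$ are polynomials, so $c$ is a polynomial. The diagonal torus of the $j$-th $SL_2$ maps into $K_{\mathbb C}$. It acts by $(z_j,w_j)\mapsto(s^2z_j,s^{-2}w_j)$ and $(\xi,\eta)\mapsto(s\xi,s^{-1}\eta)$, and fixes the other variables. By equivariance, $c$ depends on $z_j,w_j$ only through $z_jw_j$. By (8), $z_j^{2N}$ divides $cw_j^l$. Therefore $(z_jw_j)^{2N}$ divides $c$, as required.

*Step 4: degrees.* The nonzero polynomial $B_0$ is divisible by $z_1^{2N}\prod_{j\ge2}(z_jw_j)^{2N}$. Comparison with (7) gives
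$$2N+4N(n-1)\le2nN+m-1,$$
which is the asserted inequality. ∎

### Proof that $(T_m)$ holds in the cases claimed

Assume that $m\le2n-2$ for every factor of $M$ that is a $C_n$-space. We use induction on the number of components of $\Sigma$ that contain bad roots. If there are none, Lemma 2 and Proposition 7 give $(T_m)$.

Otherwise choose a $C_n$-factor, and put
$$A=\tfrac\pi2(1,\dots,1)\in\mathfrak a_1,\qquad t=\exp A.$$
Every root takes a value in $\pi\mathbb Z$ on $A$, so $t$ acts by a sign on each $\mathfrak g_\alpha+\mathfrak g_{-\alpha}$. Hence $t$ preserves $\mathfrak k$ and $\mathfrak p$. It normalizes $K$, because the isotropy group of the chosen factor is connected. The element $t^2$ is central and lies in $K$, so $t^2=1$ and $\theta(t)=t$. Also $t\notin K$.

Thus $\tau(gK)=gtK$ is a fixed-point-free isometric involution that commutes with $G$, and $M/\tau$ is a symmetric space. It has the same roots as $M$, and its lattice contains $\Lambda$ and $A$. The roots $\pm2x_j$ become good, and good roots stay good. By Lemma 1 and induction, $(T_m)$ holds on $M/\tau$.

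The $\tau$-even and $\tau$-odd parts of a zero-energy tensor have zero energy. The even part descends to $M/\tau$. It has zero energy there, because a closed geodesic traversed twice lifts to a closed geodesic. So the even part is potential.

It remains to treat a finite-dimensional invariant space $E$ of odd zero-energy tensors. Let $f\in F$ be as in §2.2. The involution $\tau$ acts on $F$ by
$$(\tau b)(v)=t\,b(t^{-1}v).$$
This action is $R$-linear and commutes with $X$, and $\tau f=-f$.

By Proposition 7, $f=Xu$ with $u=b/q$. Taking the homogeneous component of degree $m-1$ and then the odd part, we may assume that $u$ is homogeneous of that degree and $\tau u=-u$. Since $t$ fixes $\mathfrak a$ and acts trivially on $V_0$, the $V_0$-component of $u|_{\mathfrak a}$ vanishes. Hence
$$u|_{\mathfrak a}=\sum_{\mu\ne0}\frac{f_\mu}{i\mu},$$
which is polynomial by (1).

By Proposition 8 and our assumption on $m$, the map $u$ has no pole along any of the hypersurfaces $\Delta=0$. So $u\in F$, and the tensors in $E$ are potential. Lemma 2 now gives $(T_m)$. ∎

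## 6. Counterexamples for every $m\ge2n-1$

Suppose $M=M_1\times M'$. A closed geodesic of $M$ projects to a closed geodesic or a point of $M_1$. So for $m\ge1$, a zero-energy $m$-tensor on $M_1$ pulls back to one on $M$. If the pullback is potential, restriction to a slice $M_1\times\{\mathrm{pt}\}$ shows that the original tensor is potential. We may therefore assume that $M$ is a $C_n$-space.

**A spherical function.** By the Cartan–Helgason theorem [H2, Ch. V, §4], there is an irreducible $G$-module with highest restricted weight $2x_1$ and a $K$-fixed unit vector $v_K$. This vector is unique up to a scalar, and its highest weight component is nonzero.

The weights occurring in $v_K$ map $\Lambda=\pi\mathbb Z^n$ into $2\pi\mathbb Z$ and have length at most $|2x_1|$. So they lie in $\{0,\pm2x_1,\dots,\pm2x_n\}$. The element $t$ of §5 normalizes $K$ and acts by $-1$ on the highest weight space. Hence $tv_K=-v_K$, and the weight $0$ does not occur.

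Put $\phi(go)=n\langle gv_K,v_K\rangle$. For each $g$, the function $H\mapsto\phi(g\exp(H)o)$ is a linear combination of the functions $e^{\pm2ix_j(H)}$. By $W$-invariance,
$$\phi(\exp(H)o)=\sum_{j=1}^n\cos2x_j(H). \tag{9}$$

**Two first integrals.** Let $\mathfrak s\cong\mathfrak{su}(2)$ be the compact form of the first copy of $\mathfrak{sl}_2$ in §5. Choose $0\ne\zeta\in\mathfrak s\cap\mathfrak k$, and denote its Killing field also by $\zeta$. Regard $\Delta$ as a $G$-invariant $2n$-tensor. Define
$$J(v)=\langle\zeta,v\rangle,\qquad Q(v)=\frac{d}{d\varepsilon}\Big|_{\varepsilon=0}\Delta(v+\varepsilon\zeta).$$
These tensors have orders $1$ and $2n-1$, and $J$ is constant along geodesics.

For $H\in\mathfrak a$, the differential $d\Delta_H$ vanishes on the orthogonal complement of $\mathfrak a$ in $\mathfrak p$. Indeed, this complement is $[\mathfrak k,H]$ for regular $H$, and the general case follows by continuity. Therefore
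$$Q(g_*H)=\sum_j x_j\big(\operatorname{pr}_{\mathfrak a}(g^{-1}\zeta)\big)\,\frac{\partial\Delta}{\partial x_j}(H).$$
The right side is unchanged when $g$ is replaced by $g\exp(sH)$, so $Q$ is constant along geodesics. It vanishes whenever some $x_j(H)=0$.

**Proposition 9.** *For $m\ge2n-1$, the $m$-tensor $f=\phi\,Q\,J^{m-2n+1}$ has zero energy and is not potential.*

*Proof.* Consider a closed geodesic $g\exp(sH)o$ with $H\in\pi\mathbb Z^n$. If some $x_j(H)=0$, then $Q$ vanishes along it. Otherwise every function $e^{\pm2isx_j(H)}$ has integral zero over $[0,1]$, and so does $\phi$. Since $Q$ and $J$ are constant along the geodesic, $f$ has zero energy.

Suppose that $f$ is potential. Let $SU(2)\to G$ be the homomorphism with Lie algebra $\mathfrak s$. Pull $f$ back by the totally geodesic immersion
$$S^2\times(\mathbb R/\pi\mathbb Z)^{n-1}\to M,\qquad (g\,U(1),y)\mapsto g\exp(0,y_2,\dots,y_n)\,o,$$
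where $S^2=SU(2)/U(1)$. Scale the metric so that this sphere has radius one.

By (9), $\phi$ pulls back to $\sigma+\sum_{j\ge2}\cos2y_j$, where $\sigma$ is the height function on $S^2$. The field $\zeta$ is tangent to the immersion and rotates $S^2$ about the vertical axis. On a tangent vector $(v,\dot y)$, the tensor $\Delta$ is a nonzero constant times $|v|^2\prod_{j\ge2}\dot y_j^2$. Hence $Q$ is a nonzero constant times $J(v)\prod_{j\ge2}\dot y_j^2$.

Average the equation $f=Xh$ over translations in $y$, and take the coefficient of $\prod_{j\ge2}\dot y_j^2$. This gives a tensor $h'$ on $S^2$ with
$$Xh'=\sigma J^{l},\qquad l=m-2n+2.$$
On the unit sphere $X^2\sigma=-|v|^2\sigma$. So $|v|^2h'+J^lX\sigma$ is constant along geodesics.

The antipodal map moves each great circle along itself, so every first integral is even under this map. In particular $J$ is even, while $X\sigma$ is odd. Taking odd parts gives
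$$J^l\,X\sigma=-|v|^2\,h'_{\rm odd}.$$
At a point of the equator, the left side is a product of nonzero real linear forms. Such a product is not divisible by the positive definite form $|v|^2$. This is a contradiction. ∎

Together with §5 and Lemma 2, this completes the proof of the Theorem.

**Proof of the corollaries.** Corollary B is the case $m\in\{1,2\}$, where only $n=1$ satisfies $2n-1\le m$.

For Corollary A, note that the restricted root system of a compact group has the same type as its ordinary root system. A direct group factor $Sp(n)$ is orthogonal to the complementary factor in every bi-invariant metric. So it is a Riemannian factor and a $C_n$-space.

Conversely, suppose the group is isometric to $M_1\times M'$ with $M_1$ a $C_n$-space. The tangent spaces of the two slices through the identity are complementary ideals, and the first is simple of type $C_n$. The slices are the corresponding connected normal subgroups, and they meet only in the identity. Since $M_1$ is simply connected, it is a direct factor isomorphic to $Sp(n)$. ∎

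## References

[BE] T. N. Bailey and M. G. Eastwood, *Zero-energy fields on real projective space*, Geom. Dedicata 67 (1997), 245–258.

[BK] W. Borho and H. Kraft, *Über Bahnen und deren Deformationen bei linearen Aktionen reduktiver Gruppen*, Comment. Math. Helv. 54 (1979), 61–104.

[Br] B. Broer, *Line bundles on the cotangent bundle of the flag variety*, Invent. Math. 113 (1993), 1–20.

[CM] D. H. Collingwood and W. M. McGovern, *Nilpotent Orbits in Semisimple Lie Algebras*, Van Nostrand Reinhold, 1993.

[D] J. Dixmier, *Champs de vecteurs adjoints sur les groupes et algèbres de Lie semi-simples*, J. Reine Angew. Math. 309 (1979), 183–190.

[EG] M. Eastwood and H. Goldschmidt, *Zero-energy fields on complex projective space*, J. Differential Geom. 94 (2013), 129–157; arXiv:1108.1602.

[GG] J. Gasqui and H. Goldschmidt, *Radon Transforms and the Rigidity of the Grassmannians*, Ann. of Math. Studies 156, Princeton University Press, 2004.

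[H1] S. Helgason, *Differential Geometry, Lie Groups, and Symmetric Spaces*, Academic Press, 1978.

[H2] S. Helgason, *Groups and Geometric Analysis*, Academic Press, 1984.

[I1] J. Ilmavirta, *On Radon transforms on compact Lie groups*, Proc. Amer. Math. Soc. 144 (2016), 681–691; arXiv:1410.2114.

[I2] J. Ilmavirta, *On Radon transforms on tori*, J. Fourier Anal. Appl. 21 (2015), 370–382.

[Ki] *Killing tensors and moment-image normalization for classical and exceptional symmetric spaces*, preprint (2026), arXiv:2612.11397.

[Kn] F. Knop, *The asymptotic behavior of invariant collective motion*, Invent. Math. 116 (1994), 309–328.

[KR] B. Kostant and S. Rallis, *Orbits and representations associated with symmetric spaces*, Amer. J. Math. 93 (1971), 753–809.

[KTV] S. Klein, G. Thorbergsson and L. Verhóczki, *On the Funk transform on compact symmetric spaces* (2009), arXiv:0903.4754.

[Mi] R. Michel, *Problèmes d'analyse géométrique liés à la conjecture de Blaschke*, Bull. Soc. Math. France 101 (1973), 17–69.

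[MN] V. Matveev and Y. Nikolayevsky, *On Killing tensors on Riemannian symmetric spaces*, preprint (2026), arXiv:2604.27950.

[P] D. I. Panyushev, *On covariants of reductive algebraic groups*, Indag. Math. 13 (2002), 125–129.

[T] C. Tsukamoto, *Infinitesimal Blaschke conjectures on projective spaces*, Ann. Sci. École Norm. Sup. 14 (1981), 339–356.
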